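\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}^{(2)}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\PP}{\mathbb P}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Sup-slopes and rational connectedness]{Sup-slopes and positive Chern--Ricci curvature on rationally connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact K\"ahler manifold is rationally connected if and only if it carries a hermitian metric with positive second Chern--Ricci curvature. The metric can also be taken uniformly RC-positive, which answers a question of Yang. The proof concentrates the geometry along one rational curve. As an application, we express the dimension of the rational quotient of a projective manifold in terms of hermitian curvature.
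\end{abstract}

\maketitle

\section{Introduction}

The goal of this paper is to characterize rationally connected manifolds by the curvature of a single hermitian metric.

Let $(X,g)$ be a compact connected hermitian manifold of $\dim_{\mathbb C}X=n$ with fundamental form $\omega$, and let $R_g$ be the curvature of the Chern connection. For each $(1,0)$-vector $v$, $R_g(v,\bar v)$ is a hermitian endomorphism of $TX$. We put
\begin{equation}
S_g=\sum_{i=1}^n R_g(e_i,\bar e_i),
\end{equation}
where $e_1,\dots,e_n$ is a unitary frame. The real $(1,1)$-form $\Ric(g)$ associated with $g(S_g\,\cdot,\cdot)$ is the \emph{second Chern--Ricci curvature}. Following Yang \cite{Y2}, $g$ is \emph{uniformly RC-positive} if at every point there is a vector $v$ with $R_g(v,\bar v)>0$.

For a K\"ahler metric, $\Ric(g)$ is the Ricci form. By Yau's theorem \cite{Yau}, it can be made positive exactly on Fano manifolds. These are rationally connected \cite{Ca,KMM}, but they form a small part of that class, which is closed under birational modifications. This has led to a search for hermitian curvature conditions that detect rational connectedness.

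Campana, Demailly and Peternell \cite{CDP} related the problem to positivity of the trace of the curvature. Yang proved that a compact K\"ahler manifold is projective and rationally connected if it has a hermitian metric with $\Ric>0$ \cite{Y1}, or a uniformly RC-positive one \cite{Y2}; see also \cite{Wu}. In the other direction, he obtained a Finsler substitute and asked whether a uniformly RC-positive hermitian metric always exists \cite{Y2}. The strongest converse we know of is due to Li, Zhang and Zhang \cite{LZZ}. Answering a question of Demailly and Yang, they showed that on a rationally connected manifold there are \emph{two} hermitian metrics $g$ and $h$ such that the $g$-trace of $R_h$ is positive. Their proof fixes the polarization $g$ and deforms $h$, guided by the Harder--Narasimhan filtration. It does not give $h=g$, and positivity of a trace does not provide a single direction $v$ with $R_h(v,\bar v)>0$. To our knowledge, the converses of both of Yang's theorems have remained open.

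When the metric is its own polarization, there is no fixed degree with which to measure positivity. We replace the degree by a min-max invariant, which resembles that of Guo and Song \cite{GS}. They observed that the normalizing constant of a fully nonlinear equation on a closed manifold is a \emph{sup-slope}, which can be estimated by test functions and the maximum principle without any integral formula. Write $\Delta_gu=g^{i\bar j}u_{i\bar j}$. Under a conformal change,
\begin{equation}\label{conf}
R_{e^{-u}g}(v,\bar v)=R_g(v,\bar v)+u_{v\bar v}\,\mathrm{Id},\qquad
S_{e^{-u}g}=e^{u}\,(S_g+\Delta_gu\,\mathrm{Id}).
\end{equation}
Hence, for a volume form $\Omega=e^\psi\omega^n$, the equation $\Ric(e^{-u}g)^n=e^c\Omega$ reads
\begin{equation}\label{maineqn}
F[u]=\det(S_g+\Delta_gu\,\mathrm{Id})=e^{\psi+c},\qquad c\in\mathbb R .
\end{equation}
It is elliptic on the set
$$\cE=\{u\in C^\infty(X)\mid S_g+\Delta_gu\,\mathrm{Id}>0\}.$$

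\begin{definition}\label{slopes}
Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $S_g$. The $k$-th slope of $g$ is
$$\xi_k(g)=\sup_{u\in C^\infty(X)}\min_X\Big(\frac{\lambda_1+\dots+\lambda_k}{k}+\Delta_gu\Big).$$
If $\cE\neq\emptyset$, the sup-slope of \eqref{maineqn} is $\sigma=\inf_{u\in\cE}\max_X e^{-\psi}F[u]$.
\end{definition}

Clearly $\xi_1\le\dots\le\xi_n$. By \eqref{conf}, $\xi_k(g)>0$ if and only if $g$ is conformal to a metric whose second Chern--Ricci curvature is \emph{$k$-positive}, meaning that the sum of its $k$ smallest eigenvalues is positive everywhere. Our main result is the following.

\begin{theorem}\label{thm1}
Let $X$ be a compact connected K\"ahler manifold of dimension $n\ge1$. The following are equivalent.
\begin{enumerate}
\item $X$ is projective and rationally connected.
\item $X$ admits a hermitian metric with $\Ric>0$.
\item $X$ admits a uniformly RC-positive hermitian metric.
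\item For every smooth volume form $\Omega$ there are a hermitian metric and a constant $c$ with $\Ric>0$ and $(\Ric)^n=e^c\Omega$.
\end{enumerate}
Moreover, {\rm(2)} and {\rm(3)} can be achieved by the same metric. The metric in {\rm(4)} can be found in the conformal class of any metric as in {\rm(2)}, and then $e^c$ is the sup-slope.
\end{theorem}

The construction needs only one curve, and no K\"ahler assumption.

\begin{theorem}\label{thm2}
Let $X$ be a compact connected complex manifold of dimension $n\geq2$ containing a smooth rational curve with ample normal bundle. Then $X$ admits a uniformly RC-positive hermitian metric with $\Ric>0$.
\end{theorem}

Twistor lines have normal bundle $\cO(1)^{\oplus2}$, and every finitely presented group is the fundamental group of a compact twistor space by a theorem of Taubes \cite{Ta}. So we have the following consequence.

\begin{corollary}
Every finitely presented group is the fundamental group of a compact complex threefold with a uniformly RC-positive hermitian metric satisfying $\Ric>0$.
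\end{corollary}

We next consider arbitrary projective manifolds. Recall that the rational quotient of $X$ is the base of its maximal rationally connected fibration. It is a point exactly when $X$ is rationally connected, and it has dimension $n$ exactly when $X$ is not uniruled.

\begin{theorem}\label{thm3}
Let $X$ be a projective manifold whose rational quotient has dimension $m$, and let $1\le k\le n$. Then $X$ admits a hermitian metric $g$ with $\xi_k(g)>0$ if and only if $k>m$.
\end{theorem}

For $k=n$ this is the characterization of uniruled manifolds by positive Chern scalar curvature, which follows from \cite{Y3,BDPP}. The necessity of $k>m$ is a known type of vanishing argument \cite{CDP,Y1,LZZ,ZZ}. The new part is the existence statement.

We briefly describe the proof of Theorem \ref{thm2}. On the normal bundle of the curve, holomorphic vector fields define a metric with semipositive curvature, as on homogeneous manifolds (cf.\ \cite{Us}). Ampleness of the normal bundle yields a strictly superharmonic function of polynomial growth. We insert this model into $X$ at a small scale. The superharmonic function then gives a test function for $\xi_1$ whose Laplacian is large enough to absorb all gluing errors. Our method says nothing about Yau's question \cite{Yau2} on the existence of metrics with positive holomorphic sectional curvature.

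\section{Sup-slopes and sub-solutions}

In this section $X$ is compact and connected. We start with a linear lemma that resembles the min-max principle of \cite{GS}. The constant $\mu(f)$ below is the average of $f$ against the measure determined by Gauduchon's theorem \cite{Ga}, but we never need to know this measure.

\begin{lemma}\label{linear}
For each $f\in C^\infty(X)$ there is a unique constant $\mu(f)$ such that $\Delta_gu+f=\mu(f)$ has a smooth solution. It is linear in $f$, and for every $v\in C^\infty(X)$,
\begin{equation}\label{minmax}
\min_X(\Delta_gv+f)\le\mu(f)\le\max_X(\Delta_gv+f).
\end{equation}
If $f\geq0$ and $f\not\equiv0$, then $\mu(f)>0$.
\end{lemma}

\begin{proof}
The operator $\Delta_g$ has index zero. By the maximum principle, its kernel consists of the constants and its image contains no nonzero constant. This gives existence, uniqueness and linearity. Evaluating at a maximum and at a minimum of $v-u$ gives \eqref{minmax}.

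If $f\ge0$ and $\mu(f)\le0$, then $\Delta_gu\le0$. Hence $u$ is constant and $f=\mu(f)\le 0$, so $f\equiv0$.
\end{proof}

\begin{proposition}\label{solve}
Equation \eqref{maineqn} has a solution $u\in\cE$ if and only if $\xi_1(g)>0$. The solution is unique up to a constant, and $e^c=\sigma$.
\end{proposition}

\begin{proof}
By definition, $\xi_1(g)>0$ if and only if $\cE\ne\emptyset$. Assume that this holds. For $x\in X$ and $c\in\mathbb R$, let $s_c(x)$ be the unique number $s>-\lambda_1(x)$ with $\det(S_g(x)+s\,\mathrm{Id})=e^{\psi(x)+c}$. By the implicit function theorem it is smooth in $(x,c)$, and it is strictly increasing in $c$.

A function $u$ lies in $\cE$ and solves \eqref{maineqn} if and only if $\Delta_gu=s_c$. This is solvable if and only if $\mu(s_c)=0$. By Lemma \ref{linear}, $c\mapsto\mu(s_c)$ is continuous and strictly increasing.

For $v\in\cE$, let $e^{c_-}$ and $e^{c_+}$ be the minimum and the maximum of $e^{-\psi}F[v]$. Then $s_{c_-}\le\Delta_gv\le s_{c_+}$, so $\mu(s_{c_-})\le0\le\mu(s_{c_+})$. Thus $\mu(s_c)=0$ for exactly one $c$, and $c_-\le c\le c_+$. It follows that $e^c\le\max_Xe^{-\psi}F[v]$ for all $v\in\cE$, with equality for $v=u$.
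\end{proof}

We will glue test functions with the regularized maximum $\widetilde\max$ of \cite[Chapter I, \S5]{De}. It is a smooth convex function of two variables whose partial derivatives are nonnegative with sum $1$. It agrees with the maximum outside an arbitrarily thin neighborhood of the diagonal. In particular, $\Delta_g\widetilde\max(u_1,u_2)>0$ wherever $\Delta_gu_1>0$ and $\Delta_gu_2>0$.

The next lemma is in the spirit of Greene and Wu \cite{GW}.

\begin{lemma}\label{extend}
Let $U_0\Subset U_1$ be nonempty open sets with $\overline U_1\ne X$. Let $g$ be a hermitian metric defined near $X\setminus U_0$, and let $\varphi$ be smooth near $\overline U_1\setminus U_0$. Suppose that
$$\Delta_g\varphi>0\ \text{ on }\overline U_1\setminus U_0,\qquad \min_{\partial U_0}\varphi>\max_{\partial U_1}\varphi .$$
Then there is a smooth function $w$ near $X\setminus U_0$ such that $w=\varphi$ near $\partial U_0$ and $\Delta_gw>0$ on $X\setminus U_0$.
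\end{lemma}

\begin{proof}
Extend $g|_{X\setminus U_0}$ to a hermitian metric on $X$. Choose $f\ge0$, $f\not\equiv0$, supported in $U_0$, and solve $\Delta_gG+f=\mu(f)$. By Lemma \ref{linear}, $\Delta_gG=\mu(f)>0$ on $X\setminus U_0$.

Fix $a$ with $\max_{\partial U_1}\varphi<a<\min_{\partial U_0}\varphi$. For small $b>0$ we have $a+bG<\varphi$ on $\partial U_0$ and $a+bG>\varphi$ on $\partial U_1$. Take $w=\widetilde\max(\varphi,a+bG)$ on $\overline U_1\setminus U_0$ and $w=a+bG$ outside $U_1$.
\end{proof}

It is convenient to treat the two curvature conditions together.

\begin{definition}
A hermitian metric $g$ is \emph{positive at a point} if, at that point, $S_g>0$ and $R_g(v,\bar v)>0$ for some vector $v$.
\end{definition}

Positivity on a compact set is preserved under $C^\infty$-small perturbations of the metric and of the complex structure.

\begin{lemma}\label{absorb}
Let $b\ge 0$. Suppose that at a point $x$ we have $R_g(v,\bar v)\ge-b|v|_g^2\,\mathrm{Id}$ for all $v$, and $\Delta_gu>nb$. Then $e^{-u}g$ is positive at $x$.
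\end{lemma}

\begin{proof}
We have $S_g\geq -nb\,\mathrm{Id}$, and $u_{v\bar v}\geq\Delta_gu/n>b$ for some unit vector $v$. Apply \eqref{conf}.
\end{proof}

\section{Sub-solutions on the normal bundle}

Let $N$ be the total space of $\bigoplus_{i=1}^{n-1}\cO(d_i)$ over $\PP^1$, where $n\geq2$ and all $d_i\ge1$. Let $\Gamma$ be the zero section, and put
$$d=\max_id_i,\qquad p=1/d .$$
In the standard coordinates $(z,s_1,\dots,s_{n-1})$ we set
$$\rho_i=\frac{|s_i|^2}{(1+|z|^2)^{d_i}},\qquad\rho=\sum_i\rho_i,\qquad m_\lambda(z,s)=(z,\lambda s)\quad(\lambda>0).$$
The group $SL(2,\mathbb C)$ acts on $N$. Its subgroup $SU(2)$ preserves each $\rho_i$ and is transitive on the base.

Write $W=\sum_id_is_i\partial_{s_i}$. The vector fields
$$V_1=\partial_z,\qquad V_2=\sqrt2\,\big(z\partial_z+\tfrac12W\big),\qquad V_3=z^2\partial_z+zW$$
come from an orthonormal basis of $\mathfrak{sl}(2,\mathbb C)$. The vertical fields
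$$T_{i,a}=\binom{d_i}{a}^{1/2}z^a\,\partial_{s_i},\qquad0\le a\le d_i,$$
come from an orthonormal basis of $H^0(\PP^1,\cO(d_i))$. All these fields are holomorphic on $N$, and together they span $TN$ at every point.

For $\varepsilon,\theta\ge0$, let $\eta=\varepsilon+\theta\rho$. On the set $\{\eta>0\}$ we define a hermitian metric $g_{\varepsilon,\theta}$ through its dual norm,
\begin{equation}\label{model}
|\alpha|^2_{g_{\varepsilon,\theta}}=\sum_{j=1}^3|\alpha(V_j)|^2+\eta\sum_{i,a}|\alpha(T_{i,a})|^2,\qquad\alpha\in T^*N .
\end{equation}
It is $SU(2)$-invariant. Since $m_\lambda$ preserves $V_j$ and multiplies $T_{i,a}$ by $\lambda$,
\begin{equation}\label{scale}
m_\lambda^*\,g_{\lambda^2\varepsilon,\theta}=g_{\varepsilon,\theta}.
\end{equation}
On the fiber $z=0$, formula \eqref{model} becomes
\begin{equation}\label{atzero}
|\alpha|^2=|\alpha(\partial_z)|^2+\tfrac12|\alpha(W)|^2+\eta\sum_i|\alpha(\partial_{s_i})|^2 .
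\end{equation}

\begin{lemma}\label{curv}
The metric $g=g_{\varepsilon,\theta}$ satisfies
$$R_g(v,\bar v)\ge-d\,\frac{\theta\rho}{\eta}\,|v|_g^2\,\mathrm{Id}$$
for all $v$. The metric $g_{1,0}$ is positive at every point of $\Gamma$.
\end{lemma}

\begin{proof}
The vector fields give a holomorphic surjection from a trivial bundle $E_1\oplus E_2$ onto $TN$. The metric $g$ is the quotient of the standard metric on $E_1$ and of $\eta^{-1}$ times the standard metric on $E_2$. The curvature of $E_1\oplus E_2$ is $0\oplus\ddbar\log\eta\cdot\mathrm{Id}$, and curvature increases in holomorphic quotients \cite[Chapter V, \S14]{De}. So it suffices to bound $\ddbar\log\eta$ from below.

By invariance we may work at $z=0$. There the mixed derivatives of $\log\eta$ in $z$ and $s$ vanish, $\log\eta$ is plurisubharmonic in $s$, and
$$(\log\eta)_{z\bar z}=-\frac{\theta}{\eta}\sum_id_i\rho_i\ge-d\,\frac{\theta\rho}{\eta}.$$
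Since $|dz(v)|\le|v|_g$ by \eqref{atzero}, the inequality follows.

For $g_{1,0}$, the bundle $TN|_\Gamma$ is the orthogonal sum of $\cO(2)$ and the $\cO(d_i)$, with their standard metrics. At $z=0$ on $\Gamma$, therefore,
$$R(\partial_z,\partial_{\bar z})=\mathrm{diag}(2,d_1,\dots,d_{n-1})>0.$$
The curvature in all other directions is semipositive, because $\theta=0$. Hence $S>0$ as well.
\end{proof}

The following lemma is where ampleness controls the geometry far from $\Gamma$. Call a function $\Phi$ homogeneous if $\Phi\circ m_\lambda=\lambda^{2p}\Phi$ for all $\lambda>0$.

\begin{lemma}\label{lyap}
There are a smooth positive homogeneous function $\Phi$ on $N\setminus\Gamma$ and a constant $\gamma>0$ such that
\begin{equation}\label{super}
\Delta_{g_{\varepsilon,\theta}}\Phi\le-\frac p8\,\rho^p\qquad\text{wherever}\quad 0<\varepsilon+\theta\rho\le\gamma\rho .
\end{equation}
\end{lemma}

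\begin{proof}
Let $D=\sum_id_i\rho_i\,\partial/\partial\rho_i$. If $\Phi$ is a function of $\rho_1,\dots,\rho_{n-1}$, then at $z=0$ we have $\Phi_{z\bar z}=-D\Phi$ and $W\overline W\Phi=D^2\Phi$. By \eqref{atzero},
\begin{equation}\label{lap}
\Delta_{g_{\varepsilon,\theta}}\Phi=L\Phi+\eta\sum_i\Phi_{s_i\bar s_i},\qquad L=\tfrac12D^2-D .
\end{equation}
By invariance it is enough to prove \eqref{super} at $z=0$.

For $\kappa>0$ put $w_i=\rho_i+\kappa\rho$ and $\Phi=\sum_iw_i^p$. We claim that, as $\kappa\to0$,
\begin{equation}\label{limit}
L(w_i^p)\longrightarrow\big(\tfrac12p^2d_i^2-pd_i\big)\rho_i^p\qquad\text{uniformly on }\{\rho=1\}.
\end{equation}
Indeed,
$$L(w_i^p)=p\,w_i^p\left(\frac{D^2w_i}{2w_i}-\frac{1-p}2\Big(\frac{Dw_i}{w_i}\Big)^2-\frac{Dw_i}{w_i}\right),$$
with $0\le Dw_i\le d\cdot w_i$ and $0\le D^2w_i\le d^2\cdot w_i$. Where $\rho_i\le\sqrt\kappa$, both sides of \eqref{limit} are $O(\kappa^{p/2})$. Where $\rho_i\ge\sqrt\kappa$, we have
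$$\frac{w_i}{\rho_i}=1+O(\sqrt\kappa),\qquad\frac{Dw_i}{w_i}=d_i+O(\sqrt\kappa),\qquad\frac{D^2w_i}{w_i}=d_i^2+O(\sqrt\kappa).$$
This proves \eqref{limit}.

Since $pd_i\le1\le d_i$, the limit in \eqref{limit} is at most $-\frac p2\rho_i^p$. Also $\sum_i\rho_i^p\ge\rho^p$, because $p\le1$. We can therefore fix $\kappa>0$ so that $L\Phi\le-\frac p4\rho^p$ on $\{\rho=1\}$, and hence on $N\setminus\Gamma$ by homogeneity.

For this $\kappa$, the function $\Phi$ is smooth on $N\setminus\Gamma$. By homogeneity, $\sum_i\Phi_{s_i\bar s_i}\le C_0\rho^{p-1}$ at $z=0$ for some $C_0>0$. Now \eqref{lap} gives \eqref{super} with $\gamma=p/(8C_0)$.
\end{proof}

\begin{proposition}\label{modelprop}
There are constants $\theta,\delta,\rho_*>0$ and a function $u\in C^\infty(N)$ with the following properties.
\begin{enumerate}
\item The metric $e^{-u}g_{1,\theta}$ is positive on $\{\rho\le\rho_*\}$.
\item $u=-\delta\Phi$ on a neighborhood of $\{\rho\ge\rho_*\}$.
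\item $\delta p\,\rho_*^p>16\,n(d+1)$.
\item $\Delta_{g_{\varepsilon,\theta}}\Phi\le-p/8$ on $\{\rho=1\}$ for all $0\le\varepsilon\le1/\rho_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work with $g=g_{1,0}$. By Lemma \ref{curv}, its curvature is semipositive on $N$, and it is positive on $\{\rho\le r_0\}$ for some $r_0\in(0,1)$. Let $M=\max(1,2/\gamma)$. Then $\Delta_g(-\Phi)>0$ on $\{\rho\ge M\}$ by \eqref{super}.

On the compact set $\{r_0\le\rho\le2M\}$ we have $\partial\rho\ne0$. So for a large integer $l$,
$$\Delta_g\rho^{-l}=l\rho^{-l-2}\big((l+1)|\partial\rho|_g^2-\rho\,\Delta_g\rho\big)>0$$
on this set. Put $G=1+b(\rho^{-l}-M^{-l})$. Then $G>-\Phi$ on $\{\rho=M\}$, and for large $b>0$ we have $G<-\Phi$ on $\{\rho=2M\}$. Define
$$w=\begin{cases}G,&r_0\le\rho\le M,\\ \widetilde\max(G,-\Phi),&M\le\rho\le2M,\\ -\Phi,&\rho\ge2M,\end{cases}$$
and extend $w$ smoothly over $\{\rho\le r_0\}$. Then $\Delta_gw>0$ on $\{\rho\ge r_0\}$.

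Let $u=\delta w$. For small $\delta>0$, the metric $e^{-u}g$ is still positive on $\{\rho\le r_0\}$. It is positive on $\{\rho\ge r_0\}$ by Lemma \ref{absorb} with $b=0$.

Now choose $\rho_*>2M$ so large that (3) holds. Then (2) holds too. Finally, choose $\theta\in(0,\gamma/2]$ so small that positivity persists for $e^{-u}g_{1,\theta}$ on the compact set $\{\rho\le\rho_*\}$. This is (1). Since $1/\rho_*+\theta\le\gamma$, (4) follows from \eqref{super}.
\end{proof}

From now on $\theta$ is fixed, and we write $g_\varepsilon=g_{\varepsilon,\theta}$. Because $\theta>0$, the family $g_\varepsilon$ is smooth on $N\setminus\Gamma$ up to and including $\varepsilon=0$.

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

Let $\Gamma\subset X$ be a smooth rational curve with ample normal bundle. By Grothendieck's theorem, the normal bundle is one of the bundles $N$ of Section 3.

Choose a smooth splitting $\iota:N\to TX|_\Gamma$ and a Riemannian metric on $X$. The map $\exp\circ\,\iota$ identifies a neighborhood of the zero section of $N$ with a neighborhood of $\Gamma$ in $X$, and we use this identification throughout. Let $J$ and $J_N$ be the complex structures of $X$ and $N$. The following is the differentiable form of deformation to the normal cone.

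\begin{lemma}\label{cone}
As $\lambda\to0$, $m_\lambda^*J\to J_N$ in $C^\infty$ on compact subsets of $N$.
\end{lemma}

\begin{proof}
Take local holomorphic coordinates $(z,\zeta)$ on $X$ with $\Gamma=\{\zeta=0\}$. They induce holomorphic coordinates $(z,s)$ on $N$, with $s=d\zeta$. In these coordinates
$$\exp\circ\,\iota\,(z,s)=\big(z+O(|s|),\ s+O(|s|^2)\big).$$
By Taylor's formula, the $J$-holomorphic coordinates $(z,\zeta/\lambda)$ pull back under $m_\lambda$ to functions that converge in $C^\infty_{\rm loc}$ to $(z,s)$.
\end{proof}

Regard $g_\varepsilon$ as a Riemannian metric near $\Gamma\subset X$, and let
$$h_\varepsilon=\tfrac12\big(g_\varepsilon+g_\varepsilon(J\cdot,J\cdot)\big)$$
be its $J$-hermitian part. For $\varepsilon=0$ it is defined away from $\Gamma$.

\begin{lemma}\label{neck}
There is $r_1>0$ such that, at every point with $0<\rho\le r_1$ and for every $0\le\varepsilon\le\rho/\rho_*$,
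$$R_{h_\varepsilon}(v,\bar v)\ge-(d+1)|v|^2_{h_\varepsilon}\,\mathrm{Id},\qquad\Delta_{h_\varepsilon}\Phi\le-\frac p{16}\,\rho^p .$$
Here the curvature and the Laplacian are taken with respect to $J$.
\end{lemma}

\begin{proof}
Let $x$ be such a point, and put $\lambda=\rho(x)^{1/2}$ and $\varepsilon'=\varepsilon/\lambda^2\in[0,1/\rho_*]$. Then $x=m_\lambda(x')$ with $\rho(x')=1$. By \eqref{scale}, $m_\lambda^*h_\varepsilon$ is the $m_\lambda^*J$-hermitian part of $g_{\varepsilon'}$.

On $\{\frac12\le\rho\le2\}$, the metrics $g_{\varepsilon'}$ with $0\le\varepsilon'\le1/\rho_*$ form a $C^\infty$-compact family of $J_N$-hermitian metrics. By Lemma \ref{cone}, the pair $(m_\lambda^*J,m_\lambda^*h_\varepsilon)$ differs there from $(J_N,g_{\varepsilon'})$ by a quantity tending to zero in $C^\infty$ as $\lambda\to0$, uniformly in $\varepsilon'$.

The first inequality now follows from Lemma \ref{curv}. The second follows from Proposition \ref{modelprop}(4) and the identity $\Phi\circ m_\lambda=\lambda^{2p}\Phi$.
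\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Decrease $r_1$ so that $\{\rho\le2r_1\}$ lies in the tubular neighborhood. Fix a hermitian metric $g_X$ on $X$. Fix also a cutoff function $0\le\chi\le1$, equal to $1$ near $\{\rho\le r_1\}$ and supported in $\{\rho<2r_1\}$. Put
$$\hat g_\varepsilon=\chi h_\varepsilon+(1-\chi)g_X .$$
For $\varepsilon>0$ this is a hermitian metric on $X$. As $\varepsilon\to0$, it converges smoothly to $\hat g_0$ on compact subsets of $X\setminus\Gamma$.

By homogeneity there is $r_2\in(0,r_1)$ with $\max_{\rho=r_2}\Phi<\min_{\rho=r_1}\Phi$. Let $U_0=\{\rho<r_2\}$ and $U_1=\{\rho<r_1\}$. By Lemma \ref{neck} with $\varepsilon=0$, Lemma \ref{extend} applies to $\hat g_0$ and $\varphi=-\Phi$. We obtain a function $w$, independent of $\varepsilon$, such that $w=-\Phi$ near $\partial U_0$ and $\Delta_{\hat g_0}w>0$ on $X\setminus U_0$.

With $u$ as in Proposition \ref{modelprop} and $0<\varepsilon<r_2/\rho_*$, define
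$$u_\varepsilon=\begin{cases}u\circ m_{1/\sqrt\varepsilon}&\text{on }U_0,\\ \delta\varepsilon^{-p}\,w&\text{on }X\setminus U_0.\end{cases}$$
On $\{\rho_*\varepsilon\le\rho\le r_2\}$ we have $u_\varepsilon=-\delta\varepsilon^{-p}\Phi$, so $u_\varepsilon$ is smooth on $X$. We show that $e^{-u_\varepsilon}\hat g_\varepsilon$ is positive everywhere when $\varepsilon$ is small. There are three regions.

\smallskip
(1) \emph{The region $\rho\le\rho_*\varepsilon$.} Pull back by $m_{\sqrt\varepsilon}$. By \eqref{scale} and Lemma \ref{cone}, the complex structure and the metric converge smoothly on $\{\rho\le\rho_*\}$ to $J_N$ and $e^{-u}g_1$. The limit is positive by Proposition \ref{modelprop}(1).

\smallskip
(2) \emph{The region $\rho_*\varepsilon\le\rho\le r_2$.} By Lemma \ref{neck} and Proposition \ref{modelprop}(3),
$$\Delta_{\hat g_\varepsilon}u_\varepsilon\ge\frac{\delta p}{16}\Big(\frac\rho\varepsilon\Big)^p\ge\frac{\delta p}{16}\,\rho_*^p>n(d+1).$$
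Positivity follows from Lemma \ref{neck} and Lemma \ref{absorb} with $b=d+1$.

\smallskip
(3) \emph{The region $X\setminus U_0$.} Here $\hat g_\varepsilon\to\hat g_0$ smoothly. So the curvature of $\hat g_\varepsilon$ stays bounded, and $\Delta_{\hat g_\varepsilon}w\ge c_0>0$ for small $\varepsilon$. Thus $\Delta_{\hat g_\varepsilon}u_\varepsilon\ge c_0\delta\varepsilon^{-p}\to\infty$, and Lemma \ref{absorb} applies.

\smallskip
Hence $\xi_1(\hat g_\varepsilon)>0$ for small $\varepsilon$, and $e^{-u_\varepsilon}\hat g_\varepsilon$ is the required metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The implications $(2)\Rightarrow(1)$ and $(3)\Rightarrow(1)$ are the theorems of Yang \cite{Y1,Y2} quoted in the introduction. The implication $(2)\Rightarrow(4)$ and the formula for $c$ follow from Proposition \ref{solve}, and $(4)\Rightarrow(2)$ is trivial. It remains to deduce from (1) the existence of a metric satisfying both (2) and (3).

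If $n=1$, take the Fubini--Study metric. For $n\ge2$ it suffices, by Theorem \ref{thm2}, to find a smooth rational curve with ample normal bundle.

If $n\ge3$, there is an embedding $\PP^1\to X$ along which $TX$ is ample \cite[Theorem IV.3.9]{Ko}. The normal bundle is a quotient of $TX|_{\PP^1}$, so it is ample.

If $n=2$, then $X$ is rational, so it is an iterated blow-up of $\PP^2$ or of a Hirzebruch surface. Take a general line, or a general section in a very ample class. It avoids the finitely many centers, and it lifts to a smooth rational curve of positive self-intersection.
\end{proof}

\section{The higher slopes on projective manifolds}

In this section we prove Theorem \ref{thm3}. Let $f:X\dashrightarrow Y$ be the maximal rationally connected fibration, with $Y$ smooth and projective of dimension $m$. We use two facts. First, $f$ restricts to a proper holomorphic submersion with rationally connected fibers over a Zariski open subset of $Y$ \cite[Section IV.5]{Ko}. Second, if $m\geq1$, then $Y$ is not uniruled \cite{GHS}, and so $K_Y$ is pseudoeffective \cite{BDPP}.

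We begin with the upper bound for the slope, which comes from a singular test function.

\begin{lemma}\label{upper}
If $m\ge1$, then $\xi_m(g)\le0$ for every hermitian metric $g$ on $X$.
\end{lemma}

\begin{proof}
The map $f$ is holomorphic outside a set of codimension two. Pulling back $K_Y$ and extending across this set, we obtain a pseudoeffective line bundle $A$ and a nonzero holomorphic section $\alpha$ of $\Omega^m_X\otimes A^{-1}$; see \cite{CDP}. Fix a smooth metric on $A$ with curvature $\Theta$, and a quasi-plurisubharmonic function $\varphi$ with $\Theta+\ddbar\varphi\ge0$.

Suppose that $\xi_m(g)>0$. After a conformal change we may assume that $\lambda_1+\dots+\lambda_m>0$ on $X$. Put $\phi=\log|\alpha|^2$. Where $\alpha\neq0$, the Bochner formula gives
$$\Delta_g\phi\ge\lambda_1+\dots+\lambda_m+\mathrm{tr}_g\Theta>\mathrm{tr}_g\Theta .$$
The upper semicontinuous function $\phi+\varphi$ attains a finite maximum at some point $x$, and $\alpha(x)\ne0$. Up to a constant, the smooth function $-\phi$ touches $\varphi$ from above at $x$. Hence $\Theta-\ddbar\phi\ge0$ at $x$. Taking the trace contradicts the previous inequality.
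\end{proof}

For the lower bound, the case $m=0$ is Theorem \ref{thm1}, and there is nothing to prove if $m=n$. So assume $1\le m\le n-1$.

Choose a general fiber of $f$. By Theorem \ref{thm1}, there is a hermitian metric $g$ on $X$ whose restriction to this fiber has $S>0$. By continuity, we can choose coordinates $y$ on $Y$ and a constant $c_0>0$ with the following properties: $f$ is a proper submersion over $\{|y|<4\}$, and the metric induced on each of these fibers has $S\ge2c_0\,\mathrm{Id}$. We identify functions of $y$ with their pull-backs to $X$.

For a smooth function $\Lambda=\Lambda(y)\geq 1$, put
$$g_\Lambda=g+\Lambda\,f^*|dy|^2,\qquad E=|\nabla\log\Lambda|^2+|\nabla^2\log\Lambda|,$$
where the derivatives are Euclidean. Denote by $\tau(g_\Lambda)$ the sum of the $m+1$ smallest eigenvalues of $S_{g_\Lambda}$.

\begin{lemma}\label{adiabatic}
There are constants $C$ and $\Lambda_0$, independent of $\Lambda$, such that
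$$\tau(g_\Lambda)\ge c_0-C\,\frac E\Lambda$$
at every point where $|y|\le3$ and $\Lambda\ge\Lambda_0$.
\end{lemma}

\begin{proof}
Let $\cF=\ker df$ and $Q=TX/\cF$, trivialized by the frame $\partial/\partial y_j$. The metric on $\cF$ and the orthogonal complement of $\cF$ do not depend on $\Lambda$. The quotient metric on $Q$ is $q=g_Q+\Lambda I$, where $g_Q$ is the quotient metric of $g$.

In the smooth splitting $TX=\cF\oplus Q$, the holomorphic structure is given by a $\mathrm{Hom}(Q,\cF)$-valued $(0,1)$-form $\beta$ independent of $\Lambda$. The curvature is \cite[Chapter V, \S14]{De}
$$\begin{pmatrix}R_\cF-\beta\wedge\beta^*&D\beta\\-D\beta^*&R_Q-\beta^*\wedge\beta\end{pmatrix},$$
where $D$ now denotes the induced Chern connection.

We take the trace over a $g_\Lambda$-unitary frame of vertical and horizontal vectors $v$. Vertical vectors satisfy $|v|_g=1$ and annihilate $\partial\Lambda$ and $\partial\overline\partial\Lambda$. Horizontal vectors satisfy $|v|_g=O(\Lambda^{-1/2})$. Since $q^{-1}=O(\Lambda^{-1})$, in both cases
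$$q^{-1}\partial_vq=O\big(\Lambda^{-1/2}(1+\sqrt E)\big),\qquad R_Q(v,\bar v)=O\big(\Lambda^{-1}(1+E)\big).$$

A homomorphism $Q\to\cF$ with bounded coefficients has $g_\Lambda$-norm $O(\Lambda^{-1/2})$. So the terms quadratic in $\beta$ are $O(\Lambda^{-1})$, and the off-diagonal terms are $O(\Lambda^{-1/2}+\Lambda^{-1}\sqrt E)$. The horizontal trace of $R_\cF$ is $O(\Lambda^{-1})$, and its vertical trace is the endomorphism $S_{\rm fib}$ of the induced metric on the fiber. Altogether,
$$S_{g_\Lambda}=S_{\rm fib}\oplus0+O\big(\Lambda^{-1/2}+\Lambda^{-1}E\big).$$
The sum of the $m+1$ smallest eigenvalues of $S_{\rm fib}\oplus0$ is at least $2c_0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Since $\xi_k$ is nondecreasing in $k$, Lemma \ref{upper} shows that $\xi_k(g)\le0$ for $k\le m$. It remains to find a metric with $\xi_{m+1}>0$ when $1\le m\le n-1$.

Let $\varphi(y)$ be a smooth function equal to $|y|^{-2m}$ for $|y|\ge1$. On $\{|y|\ge1\}$ we have $\sum_j\varphi_{y_j\bar y_j}=m|y|^{-2m-2}>0$. Also $\Delta_{g_\Lambda}\varphi=\mathrm{tr}_q\,\partial\overline\partial\varphi$. After increasing $\Lambda_0$, there are therefore constants $c_1,C>0$ such that, whenever $\Lambda\ge\Lambda_0$,
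\begin{equation}\label{base}
\Delta_{g_\Lambda}\varphi\ge\frac{c_1}\Lambda\quad\text{on }\{1\le|y|\le3\},\qquad|\Delta_{g_\Lambda}\varphi|\le\frac C\Lambda\quad\text{on }\{|y|\le1\}.
\end{equation}

Let $0\le\chi(y)\le1$ be a cutoff function, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. For $t\ge3$ put $\Lambda=\Lambda_0t^{2\chi}$. Then $E\le C(\log t)^2$, and $E=0$ outside $\{1\le|y|\le2\}$. Extend $g_\Lambda$ from $\{|y|\le3\}$ to a hermitian metric $\tilde g_t$ on $X$ that is independent of $t$ outside $U_0=\{|y|<2\}$.

By \eqref{base}, Lemma \ref{extend} applies with $U_1=\{|y|<3\}$. It gives $w\in C^\infty(X)$, independent of $t$, such that $w=\varphi$ on $U_0$ and $\Delta_{\tilde g_t}w>0$ on $X\setminus U_0$. We use the test function $tw$ and consider
$$P_t=\tau(\tilde g_t)+(m+1)\,t\,\Delta_{\tilde g_t}w .$$

On $\{|y|\le1\}$ we have $\Lambda=\Lambda_0t^2$ and $E=0$. Lemma \ref{adiabatic} and \eqref{base} give $P_t\ge c_0-C/t$.

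On $\{1\le|y|\le2\}$ they give
$$P_t\ge c_0+\frac{c_1t-C(\log t)^2}{\Lambda}.$$

On $X\setminus U_0$ the metric does not depend on $t$ and $\Delta_{\tilde g_t}w$ has a positive lower bound, so $P_t\to\infty$ uniformly.

Hence $\min_XP_t>0$ for large $t$. By Definition \ref{slopes}, $\xi_{m+1}(\tilde g_t)>0$.
\end{proof}

\end{document}
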